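\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obstruction}[theorem]{Sliceness obstruction}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\mer}{\mathfrak{m}}
\newcommand{\lon}{\mathfrak{l}}

\begin{document}
\title{Ribbon and slice odd pretzel knots with any number of strands}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which odd pretzel knots $P(p_1,\dots,p_n)$ with all $|p_i|\ge3$ are ribbon, confirming a conjecture of Lecuona for this family. We show that such a knot has infinite order in the smooth concordance group unless all but one of its parameters cancel in pairs. When the $|p_i|$ exceed an absolute constant, we show that every knot in the family is ribbon or of infinite order, which proves the slice-ribbon conjecture for these knots.
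\end{abstract}
\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{slice} if it is the boundary of a smooth disk in $D^4$. It is \emph{ribbon} if the disk can be chosen so that the radius function has no local maxima on its interior. Fox asked whether these two classes coincide.

\vskip2mm
{\bf Slice-ribbon conjecture.} A knot is slice only if it is ribbon.
\vskip2mm

Lisca \cite{Li} proved this for 2-bridge knots by applying Donaldson's theorem to the double branched cover. Greene and Jabuka \cite{GJ} added the Heegaard Floer correction terms to his method. They showed that a pretzel knot $P(p,q,r)$ with $p,q,r$ odd and of absolute value at least $3$ is ribbon if two of its parameters sum to zero, and has infinite concordance order otherwise. Three-stranded knots with an even parameter were treated in \cite{Le,Mi2,KLS}, and Saurabh \cite{Sa} recently settled the last of them.

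Much less is known for more strands. Bryant \cite{Br} showed that a slice odd pretzel knot with five strands and no parameter $\pm1$ must have two cancelling pairs of parameters. Lecuona \cite{Le} obtained similar necessary conditions for knots with an even parameter. These results cannot see the order of the parameters, since reordering is a mutation and preserves the double branched cover. The order does matter: $P(3,-3,5,-5,7)$ is ribbon, while Herald, Kirk and Livingston \cite{HKL} showed that $P(3,5,-3,-5,7)$ is not slice. Miller \cite{Mi1} found infinite families of such examples with four strands.

In this paper $K=P(p_1,\dots,p_n)$, where $n$ and all the $p_i$ are odd and $|p_i|\ge3$. Call the list $(p_1,\dots,p_n)$ \emph{balanced} if it is a reordering of $(r,q_1,-q_1,\dots,q_k,-q_k)$. Call it \emph{reducible} if it can be shortened to one entry by repeatedly deleting two cyclically adjacent entries $q,-q$. Each deletion is realized by a ribbon move, so a reducible list gives a ribbon knot \cite[Proposition 2.1]{Le}. Lecuona conjectured that these moves account for all ribbon pretzel knots without parameters $\pm1$ \cite[Conjecture 2.4]{Le}. Our main result is the following.

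\begin{theorem}\label{main}
Let $K=P(p_1,\dots,p_n)$, with $n$ and all $p_i$ odd and all $|p_i|\ge3$.
\begin{enumerate}
\item[(a)] If $(p_1,\dots,p_n)$ is not balanced, then $K$ has infinite order in the smooth concordance group.
\item[(b)] $K$ is ribbon if and only if $(p_1,\dots,p_n)$ is reducible.
\item[(c)] There is an absolute constant $q_0$, independent of $n$, with the following property. If all $|p_i|\ge q_0$ and $(p_1,\dots,p_n)$ is not reducible, then $K$ has infinite order in the smooth concordance group.
\end{enumerate}
\end{theorem}

For $n=3$, parts (a) and (b) are the theorem of Greene and Jabuka. Part (b) is Lecuona's conjecture for all odd pretzel knots.

\begin{corollary}
The slice-ribbon conjecture holds for odd pretzel knots with any number of strands and all $|p_i|\ge q_0$.
\end{corollary}
\begin{proof}
By part (c), a slice knot of this kind has a reducible list.
\end{proof}

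The next corollary extends Bryant's theorem to all $n$.

\begin{corollary}
If $K$ is as in theorem \ref{main} and has finite concordance order, then some reordering of its parameters gives a ribbon knot. If $n\ge3$ and $K$ has trivial Alexander polynomial, then $K$ has infinite order.
\end{corollary}
\begin{proof}
The list $(r,q_1,-q_1,\dots,q_k,-q_k)$ is reducible. The determinant of each of its reorderings is $q_1^2\cdots q_k^2$, which exceeds $1$ when $k\ge1$. Now apply part (a).
\end{proof}

\begin{remark}
The theorem stops short of the slice-ribbon conjecture for the whole family. If a list is balanced but not reducible and has an entry of absolute value less than $q_0$, we prove that the knot is not ribbon, but we do not prove that it is not slice. We have not computed $q_0$, and we expect that $q_0=3$ works. Parameters $\pm1$ are not treated; they give further ribbon knots already for $n=3$ \cite{GJ}.
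\end{remark}

For part (a) we use the obstruction of \cite{GJ}, called \emph{cubiquity} by Greene and Owens \cite{GO}. In place of the counting arguments of \cite{GJ,Br}, we test it on one well chosen vector. The outcome is a matching of the parameters, and it remains to show that matched pairs do not cross.

For part (b) we apply Donaldson's theorem again, in a cyclic cover of the double branched cover, and examine the lifts of the knot. Aceto, Kim, Park and Ray \cite{AKPR} earlier used Donaldson's theorem in branched covers to distinguish mutant pretzel links.

For part (c) we use $L^2$-signatures and the work of Cha and Orr \cite{CO,Cha}. Their vanishing theorem, like that of Casson and Gordon \cite{CG}, allows torsion at one prime only. Our groups have torsion at two primes, and proposition \ref{twoprimes} provides the required extension.

Section \ref{prelims} collects the background and proves proposition \ref{twoprimes}. Section \ref{theproof} proves theorem \ref{main} in four steps, one for each of the tools involved.

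\section{Preliminaries}\label{prelims}

\subsection{Seifert spaces and plumbings}\label{plumbings}
Let $X_0$ be the plumbing on the star with central weight $0$ and $n$ leaves of weights $p_1,\dots,p_n$. Its boundary $Y=Y(p_1,\dots,p_n)$ is the double cover of $S^3$ branched along $K$. It is Seifert fibered over $S^2$, with a fiber of order $|p_i|$ over a point $z_i$. The group $H_1(Y)$ is generated by the regular fiber $h$ and the meridians $\mu_i$ of the leaves, subject to
\[
p_i\mu_i+h=0,\qquad \sum_i\mu_i=0 .
\]
Here $\mu_i$ projects to a small loop about $z_i$. If $p_i=-p_j$, there is a character
\[
\chi_{ij}:H_1(Y)\to\Z/|p_i|,\qquad \mu_i\mapsto1,\quad\mu_j\mapsto-1,
\]
which vanishes on $h$ and on the other $\mu_k$.

We recall Montesinos' description of the preimage $\widehat K\subset Y$ of $K$; see \cite[Chapter 12]{BZ}. The points $z_1,\dots,z_n$ lie in this order on the equator, and the covering involution lies over the reflection in the equator. The knot $\widehat K$ meets each regular fiber over the equator twice. It meets a fibered solid torus around each singular fiber in diameters of two meridian disks. Since $p_i$ is odd, these diameters project to arcs passing straight through $z_i$. So $\widehat K$ projects to a loop running twice around the equator.

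Diagonalizing the intersection form gives
\begin{equation}\label{sig}
\sigma(X_0)=\sum_i\sgn(p_i)-\sgn\Big(\sum_i\frac1{p_i}\Big),
\end{equation}
and this number is the signature of $K$ \cite{Br}. The sum $\sum1/p_i$ is nonzero because $n$ and the $p_i$ are odd. If $K$ has finite order, then after taking a mirror image we have
\begin{equation}\label{normal}
\sum_i\frac1{p_i}>0,\qquad \#\{i:p_i>0\}=\#\{i:p_i<0\}+1 .
\end{equation}

Whenever $\sum1/p_i>0$, the manifold $Y$ also bounds a negative definite star-shaped plumbing $X$ \cite{NR,Le}. Its central vertex has weight $-\#\{i:p_i>0\}$ and meridian $h$. Each $p_j<0$ contributes a leaf $w_j$ with weight $p_j$ and meridian $\mu_j$. Each $p_i>0$ contributes a chain $v_{i,1},\dots,v_{i,p_i-1}$ of vertices of weight $-2$, with $v_{i,1}$ next to the center. The meridian of $v_{i,s}$ is homologous to $-(p_i-s)\mu_i$. For a connected sum of such 3-manifolds we let $X$ be the boundary sum of their plumbings.

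\subsection{Definite 4-manifolds and a lattice obstruction}\label{lattice}
Let $Y=\partial X$ be as above, and let $W$ be a compact smooth 4-manifold with $\partial W=Y$ such that $Z=X\cup_Y-W$ is negative definite. By Donaldson's theorem \cite{Do}, $H_2(Z)/\mathrm{Tors}$ with the negative of its intersection form is the standard lattice $(\Z^m,\langle\,,\rangle)$. It contains $\Lambda=H_2(X)$ as a sublattice.

Since $H_1(X)=0$, the Mayer--Vietoris sequence identifies the kernel of $H_1(Y)\to H_1(W)$ with the image of $H_2(Z)\to H_2(X,Y)\to H_1(Y)$. So this kernel consists of the classes
\begin{equation}\label{kernel}
\sum_{v}\langle e,v\rangle\,\mu_v,\qquad e\in\Z^m,
\end{equation}
where $v$ runs over the vertices and $\mu_v$ is the meridian of $v$. The class \eqref{kernel} depends only on $e$ modulo $\Lambda$.

\begin{obstruction}[\cite{GJ}, \cite{GO}]\label{cube}
Suppose that $W$ is a rational homology ball. For every $\xi\in\Z^m$ with all coordinates odd, the coset $\xi+2\Lambda$ contains a vector with all coordinates $\pm1$.
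\end{obstruction}
\begin{proof}
Up to torsion, $\xi$ is the first Chern class of a spin$^c$ structure on $Z$. Its restriction to $Y$ extends over $W$, and so has correction term $0$ \cite{OS1}. In each tree of $X$ only the central vertex can have valence larger than the absolute value of its weight. By \cite{OS2} and additivity, the correction term is therefore the maximum of $(m-\langle\xi',\xi'\rangle)/4$ over $\xi'\in\xi+2\Lambda$. A vector with odd coordinates and norm $m$ has all coordinates $\pm1$.
\end{proof}

This applies to the double cover $W$ of $D^4$ branched along a slice disk, which is a rational homology ball \cite{CG}.

\subsection{$L^2$-signatures}\label{ltwo}
Let $M$ be a closed oriented 3-manifold and $\phi:\pi_1(M)\to G$ a homomorphism. If $M=\partial V$ and $\phi$ extends over $V$, the Cheeger--Gromov invariant is
\[
\rho(M,\phi)=\sigma^{(2)}(V,\phi)-\sigma(V).
\]
It is defined for all $(M,\phi)$, changes sign with the orientation, and vanishes for trivial $\phi$. It is unchanged when $G$ is enlarged, as are the $L^2$-Betti numbers $b_i^{(2)}$. See \cite{Cha} for these facts. We also need the following results.
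\begin{enumerate}
\item[(R1)] For each $M$ there is a constant bounding $|\rho(M,\phi)|$ for all $G$ and $\phi$ \cite{ChG}.
\item[(R2)] Let $G_1\supset G_2\supset\cdots$ be normal subgroups of finite index in $G$ with trivial intersection. Then $b_i^{(2)}$ and $\sigma^{(2)}$ of a compact manifold over $G$ are the limits of the Betti numbers and signatures of its $G/G_k$-covers, divided by $[G:G_k]$ \cite{Lu,LS}.
\item[(R3)] Let $\ell$ be a prime. Suppose $G$ has a finite subnormal series whose factors are abelian and have only $\ell$-primary torsion. Then a finite CW pair over $G$ with vanishing integral homology has vanishing $L^2$-Betti numbers \cite[Section 6]{CO}.
\item[(R4)] Let $q$ be odd, let $\ell$ be a prime dividing $q$, and let $\phi:\pi_1(L(q,2))\to\Z/\ell$ be onto. Then $|\rho(L(q,2),\phi)|\ge \frac{4}{27}q-1$.
\end{enumerate}
To see (R4), recall from \cite{APS} that the round lens space has, up to a sign fixed by conventions, $\eta$-invariant $\eta_q=4s(2,q)=(q-1)(q-5)/6q$, where $s$ is the Dedekind sum. Hence
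\[
\pm\rho=\eta_q-\frac1\ell\,\eta_{q/\ell}=\frac q6\Big(1-\frac1{\ell^2}\Big)-1+\frac1\ell .
\]

The next lemma is a crude form of Wall's non-additivity formula.

\begin{lemma}\label{wall}
Let $N_1,N_2,N_3$ be compact oriented 3-manifolds with the same boundary $\Sigma$, and with maps to $BG$ that agree on $\Sigma$. Then
\[
|\rho(N_1\cup-N_2)+\rho(N_2\cup-N_3)+\rho(N_3\cup-N_1)|
\]
is bounded by a constant depending only on $\Sigma$.
\end{lemma}
\begin{proof}
Take the product of $\Sigma$ with a hexagon and attach the $N_a\times[0,1]$ along alternate sides. This gives a 4-manifold $V$ over $G$ bounded by the three closed manifolds. With ordinary or von Neumann coefficients, the intersection form of $V$ annihilates the image of $\bigoplus H_2(N_a)$, since each $N_a$ can be pushed into $\partial V$. The quotient of $H_2(V)$ by this image embeds in $H_1(\Sigma)^2$. So both signatures of $V$ are bounded by twice the number of 1-cells of $\Sigma$.
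\end{proof}

\subsection{Algebraic topology}\label{algtop}
A character of prime power order can have large twisted homology if the underlying complex has much torsion at that prime. The next lemma shows that one can avoid this by changing the character away from the boundary. It is in the spirit of Gerstenhaber and Rothaus \cite{GR}, and the determinant identity in its proof is a familiar one from the Fox calculus.

\begin{lemma}\label{extend}
Let $V$ be a compact connected smooth 4-manifold with nonempty boundary, and let $\omega:H_1(V)\to U(1)$ have prime power order. There is a character $\omega':H_1(V)\to U(1)$ that agrees with $\omega$ on $\partial V$ and satisfies
\[
\dim H_1(V,\partial V;\C_{\omega'})\le\dim H_1(V,\partial V;\Q).
\]
\end{lemma}
\begin{proof}
We may assume that $\omega$ is nontrivial. Let $b=\dim H_1(V,\partial V;\Q)$. Let $B$ be the union of $\partial V$ with $b$ disjoint properly embedded arcs representing a basis. Then $H=H_1(V,B)$ is finite, so $B$ is connected and $H=H_1(V)/\operatorname{im}H_1(B)$. Adding an arc lowers the dimension of the twisted first homology by at most one. So it suffices to find a character $\beta$ of $H$ with $H_1(V,B;\C_{\omega\beta})=0$.

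Replace $(V,B)$ by a homotopy equivalent CW pair with one vertex. Let $x_1,\dots,x_g$ be the 1-cells outside $B$. The boundaries of the relative 2-cells span a sublattice of index $|H|$ in $\Z^g$. Choose $g$ integral combinations of 2-cells whose boundaries form a basis of this sublattice. Their boundaries in the universal abelian cover form a $g\times g$ matrix $E$ over $\Z[H_1(V)]$, and $\det E$ has augmentation $\pm|H|$.

Let $\bar E$ be the image of $E$ over $\Z[H]$. The 1-cells of $B$ are trivial in $H$, so $\partial^2=0$ says that $\bar E$ annihilates the vector $(x_1-1,\dots,x_g-1)$. Thus $(x_i-1)\det\bar E=0$ for all $i$. The $x_i$ generate $H$, so $\det \bar E$ is a multiple of $\sum_{x\in H}x$. Comparing augmentations gives
\[
\det\bar E=\pm\sum_{x\in H}x .
\]
Let $\zeta$ generate the image of $\omega$, with order a power of the prime $\ell$. Map $\Z[H_1(V)]$ to $\Z[\zeta][H]$ by $x\mapsto\omega(x)\bar x$. Modulo $1-\zeta$, the image of $\det E$ is $\pm\sum_{x\in H} x$, which is nonzero in $\mathbb F_\ell[H]$. So this image is nonzero in $\C[H]$, and some character $\beta$ of $H$ does not kill it. For this $\beta$ the twisted boundary map onto the relative 1-chains is surjective.
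\end{proof}

Now let $V$ be the exterior of a slice disk, so that $M=\partial V$ is zero surgery on the knot. Call a surjection $\phi:\pi_1(V)\to\Gamma$ \emph{admissible} if $\Gamma$ is residually finite, $\Gamma$ satisfies the hypothesis of (R3) for some prime, and the abelianization $\pi_1(V)\to\Z$ factors through $\phi$.

Let $C$ be a cyclic group of odd prime power order, and let $\delta':\pi_1(V)\to C\rtimes\Z/2$ be a homomorphism to the dihedral group that sends meridians to reflections. Then $\phi$ and $\delta'$ combine to give
\[
\phi':\pi_1(V)\to G=C\rtimes\Gamma,
\]
where $\Gamma$ acts on $C$ by the sign $\Gamma\to\Z\to\{\pm1\}$. The primes attached to $\Gamma$ and to $C$ need not be the same.

\begin{proposition}\label{twoprimes}
If $\phi$ is admissible, then $\rho(M,\phi)=0$, $b_1^{(2)}(M,\phi)=0$, and
\[
|\rho(M,\phi')|\le b_1^{(2)}(M,\phi').
\]
\end{proposition}
\begin{proof}
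The first two claims are the amenable signature theorem of \cite{CO,Cha}. Indeed, a meridian has infinite order in $\Gamma$ and its inclusion into $V$ is a homology equivalence. By (R3) and duality, all $L^2$-Betti numbers of $V$, $(V,M)$ and $M$ with respect to $\phi$ vanish. Also $\sigma(V)=0$.

Choose nested normal subgroups $\Gamma_k\subset\Gamma$ of finite index and with trivial intersection, all acting trivially on $C$. They are normal in $G$. Let $V_k$ be the connected cover of $V$ given by $\phi$ and $\Gamma_k$. The $G/\Gamma_k$-cover of $V$ given by $\phi'$ is the $C$-cover of $V_k$ given by $\delta'$. Its signature is the sum of the twisted signatures $\sigma(V_k,\omega)$ over the characters $\omega$ of $C$.

For each $\omega$, choose $\omega'$ on $V_k$ by lemma \ref{extend}. The difference $\sigma(V_k,\omega)-\sigma(V_k)$ depends only on the restriction of $\omega$ to the boundary \cite{APS}. Thus $\sigma(V_k,\omega)=\sigma(V_k,\omega')$. Since $V_k$ has Euler characteristic zero, duality and the exact sequence of the pair give
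\begin{align*}
|\sigma(V_k,\omega')|&\le b_2(V_k;\omega')\le b_1(V_k;\omega')+b_3(V_k;\omega')\\
&\le b_1(\partial V_k;\omega)+2b_1(V_k,\partial V_k;\Q).
\end{align*}
Sum over $\omega$, divide by $[G:\Gamma_k]$, and apply (R2). The last term tends to $2b_1^{(2)}(V,M,\phi)=0$, and the inequality follows.
\end{proof}

\section{Proof of theorem \ref{main}}\label{theproof}

A \emph{matching} of $(p_1,\dots,p_n)$ is a partition of all but one of the indices into pairs $\{i,i'\}$ with $p_i=-p_{i'}$. A matching exists exactly when the list is balanced. Two pairs \emph{cross} if their indices alternate in the cyclic order. The \emph{size} of the pair $\{i,i'\}$ is $|p_i|$.

\begin{lemma}\label{words}
If a list has a matching in which no two pairs of different sizes cross, then it is reducible.
\end{lemma}
\begin{proof}
Cut the cyclic order at the unmatched index. Group the pairs into the connected components of the crossing relation. Within a component all pairs have the same size $q$. If an index of one component lies between two consecutive indices of another, then so does its whole component. So a component of shortest span occupies consecutive positions. It has equally many entries $q$ and $-q$, and can therefore be removed by adjacent deletions. Now use induction.
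\end{proof}

\subsection{Input from Donaldson theory}\label{don}
Let $Y$ be a connected sum of Seifert spaces as in section \ref{plumbings}. Assume that each summand has odd parameters of absolute value at least $3$, whose reciprocals have positive sum. Write $I$ and $J$ for the sets of all indices of positive and of negative parameters. Write $I_B$ and $J_B$ for those in a summand $B$, and $v_B$ for its central vertex. Put $q_j=-p_j$ for $j\in J$.

\begin{proposition}\label{embedding}
Suppose that $X\cup_Y-W$ is negative definite with second Betti number $m=\sum_{i\in I}p_i$. Then $\Z^m$ has an orthonormal basis $\{e_{i,s}: i\in I,\ 1\le s\le p_i\}$ in which
\[
v_{i,s}=e_{i,s}-e_{i,s+1},\qquad v_B=-\sum_{i\in I_B}e_{i,1},\qquad w_j=\sum_{i\in I}a_{ji}E_i ,
\]
where $E_i=\sum_se_{i,s}$. The integers $a_{ji}$ satisfy
\begin{equation}\label{matrix}
\sum_{i\in I}p_ia_{ji}a_{li}=\begin{cases}q_j&j=l,\\0&j\ne l,\end{cases}
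\qquad\quad
\sum_{i\in I_B}a_{ji}=\begin{cases}1&j\in J_B,\\0&j\notin J_B.\end{cases}
\end{equation}
The kernel of $H_1(Y)\to H_1(W)$ is generated by the classes
\begin{equation}\label{gens}
\mu_i+\sum_{j\in J}a_{ji}\mu_j,\qquad i\in I .
\end{equation}
\end{proposition}
\begin{proof}
We argue as in \cite{GJ}. Suppose the first $s$ vertices of a chain are $e_1-e_2,\dots,e_s-e_{s+1}$. The next vertex has a common coefficient $c$ on $e_1,\dots,e_s$ and coefficient $c+1$ on $e_{s+1}$. It has norm $2$. So up to symmetry it is $e_{s+1}-e_{s+2}$, unless $s=2$ and it is $-e_1-e_2$. In the latter case the first and third vertices are congruent modulo $2$, and there can be no fourth. This is impossible, as the chains have even length.

Thus the $i$-th chain has the stated form and involves $p_i\ge3$ coordinates. A vector orthogonal to it is constant on these coordinates. So different chains have disjoint supports, and these supports exhaust the basis.

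For $i\in I_B$, the coefficients of $v_B$ on the $i$-th chain are $(c-1,c,\dots,c)$ for some $c$. They contribute at least $1$ to the norm, with equality only if $c=0$. Since $v_B$ has norm $|I_B|$, it has the stated form. Each $w_j$ is orthogonal to all chains, and its pairings with $w_l$ and $v_B$ give \eqref{matrix}.

Finally, the $e_{i,p_i}$ generate $\Z^m/\Lambda$. Substituting them in \eqref{kernel} gives \eqref{gens}.
\end{proof}

Call row $j$ of the matrix $(a_{ji})$ \emph{standard} if it has only one nonzero entry $a_{ji}$. In that case \eqref{matrix} shows that $a_{ji}=1$, that $i$ and $j$ belong to the same summand, that $q_j=p_i$, and that column $i$ has no other nonzero entry. By \eqref{gens}, the character $\chi_{ij}$ then vanishes on the kernel of $H_1(Y)\to H_1(W)$.

\subsection{Input from Heegaard Floer theory}\label{hf}
The next proposition proves part (a) of theorem \ref{main}.

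\begin{proposition}\label{matching}
Suppose that $K$ satisfies \eqref{normal} and that $\#^NK$ is slice for some $N\ge1$. Let $W$ be the double cover of $D^4$ branched along a slice disk. Then each of the $N$ copies of the list has a matching such that, for every pair $\{i,i'\}$ in it, $\chi_{ii'}$ vanishes on the kernel of $H_1(\partial W)\to H_1(W)$.
\end{proposition}
\begin{proof}
By \eqref{normal} we have $|I_B|=|J_B|+1$ for each $B$. So $X$ has rank $\sum_{i\in I}p_i$, and proposition \ref{embedding} applies. It suffices to show that every row is standard.

Suppose not. Discard each standard row together with the column of its nonzero entry. If a summand has no rows left, its one remaining column is zero by \eqref{matrix}, and we discard that too. From now on $I,J,I_B,J_B$ denote what remains. The equations \eqref{matrix} and $|I_B|=|J_B|+1$ still hold, and every remaining $J_B$ is nonempty. Every row has odd sum and at least two nonzero entries, so
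\begin{equation}\label{three}
\sum_{i\in I}a_{ji}^2\ge3\qquad(j\in J).
\end{equation}

For $i\in I$, choose $\epsilon_i\in\{0,1\}$ so that $p_i\sum_{j\in J}a_{ji}+\epsilon_i$ is odd. Choose a vector $\xi$ with odd coordinates such that $\langle\xi,E_i\rangle$ equals this number for all $i\in I$. Apply obstruction \ref{cube}, and pair the resulting vector with each $E_i$. We obtain odd integers $\nu_j$ and even integers $\tau_B$ such that the integers $y_i=\sum_{j\in J}\nu_ja_{ji}$ satisfy
\begin{equation}\label{box}
|p_iy_i+\epsilon_i-\tau_B|\le p_i\qquad(i\in I_B).
\end{equation}

We claim that for each $B$,
\begin{equation}\label{upper}
\sum_{i\in I_B}|y_i|\le\sum_{j\in J_B}|\nu_j| .
\end{equation}
By \eqref{matrix}, $\sum_{I_B}y_i=\sum_{J_B}\nu_j$. If $\tau_B\ge2$, then \eqref{box} gives $y_i\ge0$ on $I_B$. If $\tau_B\le-2$, it gives $y_i\le0$ on $I_B$. The claim follows in both cases. If $\tau_B=0$, then \eqref{box} gives $|y_i|\le1$. So the left side of \eqref{upper} is at most $|J_B|+1$. It also has the parity of $|J_B|$, and is therefore at most $|J_B|$. This proves the claim.

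For the opposite inequality, orthogonality of the rows gives $q_j\nu_j=\sum_ip_ia_{ji}y_i$. The number $\sum_jp_ia_{ji}^2/q_j$ is the squared length of the projection of the unit vector $E_i/\sqrt{p_i}$ to the span of the $w_j$, $j\in J$. Hence
\begin{equation}\label{lower}
\sum_j|\nu_j|\le\sum_{i,j}\frac{p_i|a_{ji}|}{q_j}|y_i|\le\sum_{i,j}\frac{p_ia_{ji}^2}{q_j}|y_i|\le\sum_i|y_i| .
\end{equation}
So equality holds throughout \eqref{upper} and \eqref{lower}. Let $S=\{i:y_i\ne0\}$. For $i\in S$ and $j\in J$ we conclude that $a_{ji}y_i\nu_j\ge0$, that $|a_{ji}|\le1$, and that $E_i$ lies in the span of the $w_j$. For distinct $i,i'\in S$ it follows that
\[
0=\langle E_i,E_{i'}\rangle=\sum_j\frac{p_ip_{i'}a_{ji}a_{ji'}}{q_j}.
\]
Every nonzero term here has the sign of $y_iy_{i'}$, so all the terms vanish. As $\nu_j\neq0$, each row $j$ therefore has exactly one nonzero entry $a_{ji}=\pm1$ with $i\in S$. For this $i$ we have $q_j|\nu_j|=p_i|y_i|$.

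By \eqref{three}, $I\setminus S$ is nonempty. Choose $i_*\in I\setminus S$ with $p_{i_*}$ least, and let $B$ be its summand. By \eqref{box}, $|\tau_B|\le p_{i_*}+1$. Since \eqref{upper} is an equality, there is some $i\in I_B\cap S$. Choose $j$ with $a_{ji}\ne0$. Then \eqref{three} and \eqref{box} give
\[
p_i+2p_{i_*}\le q_j\le p_i|y_i|\le p_i+|\tau_B|+1\le p_i+p_{i_*}+2 .
\]
This contradicts $p_{i_*}\ge3$.
\end{proof}

\subsection{Input from cyclic covers}\label{covers}
By lemma \ref{words}, part (b) of theorem \ref{main} follows from the next proposition.

\begin{proposition}\label{ribbon}
Suppose that $K$ satisfies \eqref{normal} and bounds a ribbon disk. Then no two pairs cross in the matching that proposition \ref{matching} assigns to this disk.
\end{proposition}
\begin{proof}
Since the disk is ribbon, $\pi_1(Y)\to\pi_1(W)$ is onto. Let $r$ be the unmatched parameter, which is positive by \eqref{normal}. Suppose that $\{i,i'\}$ and $\{j,j'\}$ cross, with $p_i=p>0$ and $p_j=q>0$. Choose a prime $\ell$ dividing $p$. The reduction of $\chi_{ii'}$ modulo $\ell$ descends to $H_1(W)$. It defines an $\ell$-fold cover $\widetilde W\to W$ with connected boundary $\widetilde Y$.

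\emph{The cover is definite.} The cover $\widetilde Y\to Y$ extends to a cover $\widetilde X_0\to X_0$ branched along the spheres of the leaves $i$ and $i'$. The manifold $\widetilde X_0$ is again a star plumbing with central weight $0$. It has leaves of weights $p/\ell$ and $-p/\ell$, and $\ell$ copies of each other leaf. The reciprocals of these weights sum to $\ell/r>0$. So $\widetilde Y$ is a rational homology sphere, and \eqref{sig} gives $\sigma(\widetilde X_0)=\ell-1$.

The closed manifold $X_0\cup-W$ has signature $0$, and the branch surface has self-intersection $p-p=0$. By the signature formula for cyclic branched covers \cite{Hi}, $\widetilde X_0\cup-\widetilde W$ also has signature $0$. Thus $\sigma(\widetilde W)=\ell-1$. The map $\pi_1(\widetilde Y)\to\pi_1(\widetilde W)$ is onto, so $b_1(\widetilde W)=b_3(\widetilde W)=0$. The Euler characteristic of $\widetilde W$ is $\ell$, so $b_2(\widetilde W)=\ell-1$. Hence $\widetilde W$ is positive definite.

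\emph{A character that extends.} If $p=\ell$, blow down the two leaves of weight $\pm1$. Then $\widetilde Y$ is of the type considered in section \ref{don}, with $\ell$ more positive than negative parameters. Let $\widetilde X$ be its negative definite plumbing. The manifold $\widetilde X\cup-\widetilde W$ is negative definite, and its second Betti number is the sum of the positive parameters. So proposition \ref{embedding} applies. Denote its matrix by $(a_{xy})$.

Let $y$ be a lift of the index $j$. The class $\mu_y+\sum_xa_{xy}\mu_x$ dies in $\widetilde W$, so its image in $H_1(Y)$ dies in $W$. Applying $\chi_{jj'}$ to this image gives
\[
\sum_{x\text{ over }j'}a_{xy}\equiv1\pmod q .
\]
Hence $a_{xy}\ne0$ for some lift $x$ of $j'$. Row $x$ has norm $q$ and column $y$ has weight $q$, so row $x$ is standard by \eqref{matrix}. Therefore $\psi=\chi_{yx}:H_1(\widetilde Y)\to\Z/q$ vanishes on every class that dies in $\widetilde W$. The knot $\widehat K$ bounds a disk in $W$, and this disk lifts. So $\psi$ vanishes on each of the $\ell$ lifts of $\widehat K$.

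\emph{The lifts of the knot.} Identify the base of $Y$ with $\C\cup\{\infty\}$ so that the equator is the real line, $z_i=0$ and $z_{i'}=\infty$. The base of $\widetilde Y$ covers it by $u\mapsto u^\ell$. The preimage of the real line consists of $\ell$ lines through $0$. Diameters of meridian disks lift to diameters. So each lift of $\widehat K$ projects to a loop running twice around one of these lines, and each line occurs.

For a loop that misses the fibers over $z_x$ and $z_y$, the value of $\psi$ is the winding number modulo $q$ of its projection in the annulus $S^2\setminus\{z_x,z_y\}$. Since the two pairs cross, $z_j$ and $z_{j'}$ have opposite signs. Thus $z_x$ and $z_y$ lie on different rays from $0$.

If these rays are opposite, any other line separates $z_x$ from $z_y$. The corresponding lift of $\widehat K$ has $\psi=\pm2$.

Otherwise, take the line through $z_y$, which misses $z_x$. Move $z_y$ to $0$ and $z_x$ to $\infty$ by a M\"obius map, so that this line becomes a circle through $0$. Each of the two laps changes the argument by the same angle $\pm\pi$ between leaving $0$ and returning to it. Push the lift off the fiber over $z_y$ by replacing its two diameters with semicircles. Each semicircle projects to an arc that changes the argument by $q\pi$ or $-q\pi$. So this lift has $\psi=\pm1$.

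In both cases $\psi\ne0$ in $\Z/q$, a contradiction.
\end{proof}

\subsection{Input from $L^2$-signatures}\label{final}
For a general slice disk the cover $\widetilde W$ need not exist, and need not be definite when it does. To prove part (c) we argue differently.

Suppose that $K$ satisfies \eqref{normal}, that $\#^NK$ is slice, and that the list is not reducible. Let $V$ be the exterior of a slice disk, let $M=\partial V$, and let $W$ be the double branched cover. Fix the matchings of proposition \ref{matching}. The unmatched parameter in each summand is $r=p_1+\dots+p_n>0$. By lemma \ref{words}, the first summand has crossing pairs $\{i,i'\}$ and $\{j,j'\}$ of different sizes $p$ and $q$. We name them so that $p\ne r$ and $p_i=p$. We will show that $q$ is bounded by an absolute constant, which proves part (c).

Let $x_k$ and $y_k$ be the Wirtinger generators of the top and bottom arcs joining the twist regions $k-1$ and $k$ of $K$. The element $c_k=x_{k+1}^{-1}x_k$ is a loop around the $k$-th twist region. Write $p_k=2m_k-1$. With suitable conventions, the group of $K$ is generated by the $x_k$ and $y_k$, $k\in\Z/n$, subject to
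\begin{equation}\label{wirt}
y_{k+1}=c_k^{m_k}x_kc_k^{-m_k},\qquad y_k=c_k^{m_k-1}x_{k+1}c_k^{1-m_k}.
\end{equation}
Each such pair of relations implies $x_ky_k=x_{k+1}y_{k+1}$. In the double branched cover this element lifts to $\pm h$, and $c_k$ lifts to $\pm\mu_k$ modulo $h$.

Let $\ell$ be an odd prime, and let $\chi:H_1(\partial W)\to\Z/\ell$ be a sum of reductions of characters of matched pairs. It extends to $H_1(W)\to\Z/\ell^s$ for some $s$, where $\Z/\ell\subset\Z/\ell^s$. The covering involution acts on $H_1(W)$ by $-1$. So we obtain a homomorphism
\[
\delta:\pi_1(V)\to\Z/\ell^s\rtimes\Z/2,
\]
which we call a \emph{dihedral extension} of $\chi$. It sends $x_k$ and $y_k$ to the same reflection. It sends $c_k$ to the identity if $\chi(\mu_k)=0$, and to a rotation of order $\ell$ otherwise.

\begin{proposition}\label{separate}
There is an admissible $\phi:\pi_1(V)\to\Gamma$ that sends one of $c_j,c_{j'}$ to the identity and the other to an element of infinite order.
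\end{proposition}
\begin{proof}
Choose a prime $\ell$ dividing $p$. Let $\chi$ be the sum modulo $\ell$ of the characters of all matched pairs of size $p$, in all summands, except $\{i,i'\}$. Let $\delta$ be a dihedral extension of $\chi$. Call an index $k$ \emph{live} if $\delta(c_k)=1$. Then $j$ and $j'$ are live. Since $r\ne p$, the only live indices with parameter $\pm p$ are $i$ and $i'$.

Let $R=\C^2$ be the standard representation of the dihedral group. Put $\theta=(p+1)/(p-1)$. For $z\in\{\theta,\theta^{-1}\}$, let $D_z=\C(t)/\C[t]_{(t-z)}$. This is an injective $\C[t^{\pm1}]$-module, on which polynomials not vanishing at $z$ act invertibly. Let $\pi_1(V)$ act on $U_z=R\otimes D_z$ by $\delta$ on the first factor and by the abelianization on the second.

\emph{Cocycles on one summand.} Put $s_k=\delta(x_k)$ and $\gamma_k=\delta(c_k)$. Both $x_k$ and $y_k$ act on $U_z$ as $T_k=ts_k$, and $1\pm T_k$ is invertible. For a 1-cocycle $f$ with values in $U_z$, the elements
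\[
\eta_k=f(y_k)-f(x_k)
\]
depend only on the class of $f$. Set
\[
\alpha_k(T)=m_k-(m_k-1)T,\qquad\beta_k(T)=(m_k-1)-m_kT .
\]
If $k$ is live, then \eqref{wirt} gives
\begin{equation}\label{live}
\eta_k=\beta_k(T_k)f(c_k),\qquad\eta_{k+1}=\alpha_k(T_k)f(c_k).
\end{equation}
As $\alpha_k-\beta_k=1+T$, these equations have a solution $f(c_k)$, necessarily unique, exactly when $\alpha_k(T_k)\eta_k=\beta_k(T_k)\eta_{k+1}$.

If $k$ is not live, then $1-\gamma_k$ is invertible, and we may subtract a coboundary to get $f(c_k)=0$. Then $f(x_k)=f(x_{k+1})=v$, say. Since $\gamma_k^{2m_k-1}=1$, the relations \eqref{wirt} give $\eta_k=(\gamma_k^{-m_k}-1)v$ and $\eta_{k+1}=(\gamma_k^{m_k}-1)v$. These equations have a solution $v$ exactly when $\eta_{k+1}=-\gamma_k^{m_k}\eta_k$.

The element $x_ky_k$ acts as $t^2$, so each class has a unique representative with $f(x_ky_k)=0$. For this representative $f(x_k)=-(1+T_k)^{-1}T_k\eta_k$. So $(\eta_k)$ determines the class. Conversely, suppose $(\eta_k)$ satisfies the relations above. It then comes from a cocycle on each twist region, whose group is free on $x_k$ and $x_{k+1}$. Normalized in this way, these cocycles agree on the shared generators and define a cocycle on the knot group.

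The rotation $\gamma_k^{m_k}$ conjugates $s_k$ to $s_{k+1}$. It is the unique square root of $\gamma_k$ in $\Z/\ell^s$, so $\prod_k\gamma_k^{m_k}=1$. Use these rotations to carry every $\eta_k$ back to $k=1$, and split $R$ into the eigenspaces of $s_1$. We obtain two cyclic systems with unknowns in $D_z$, one for $T=t$ and one for $T=-t$:
\begin{equation}\label{system}
\alpha_k(T)\eta_k=\beta_k(T)\eta_{k+1}\ \ (k\text{ live}),\qquad\eta_{k+1}=-\eta_k\ \ (k\text{ not live}).
\end{equation}

\emph{Solving the systems.} The roots of $\alpha_k$ and $\beta_k$ are the positive numbers $\big(\frac{p_k+1}{p_k-1}\big)^{\pm1}$. So all coefficients in \eqref{system} are invertible, except when $T=t$ and $k\in\{i,i'\}$. Negating $p_k$ replaces $(\alpha_k,\beta_k)$ by $(-\beta_k,-\alpha_k)$. Thus the factors $\eta_{k+1}/\eta_k$ of a matched pair cancel, whether or not it is live. The factor $\Phi$ of the unmatched index has $\Phi-1$ invertible, because $\alpha_k-\beta_k=1+T$. Hence a system with invertible coefficients has only the zero solution.

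This leaves the system $T=t$ in the first summand. Take $z=\theta$, so that $\alpha_i$ is a unit times $t-\theta$ and $\beta_i$ is invertible. Then $\eta_{i+1}=\beta_i^{-1}\alpha_i\eta_i$, and the relation at $i'$ reads $\beta_i\eta_{i'}=\alpha_i\eta_{i'+1}$. Going once around the cycle gives the single condition $(\Phi-1)\alpha_i\eta_i=0$, that is, $(t-\theta)\eta_i=0$. So the solutions form a one-dimensional space. A nonzero solution has
\[
\eta_{i+1}=\dots=\eta_{i'}=0,\qquad\eta_{i'+1},\dots,\eta_i\text{ all nonzero}.
\]
For $z=\theta^{-1}$ the same holds with $i$ and $i'$ exchanged.

Meridians and the boundary torus are acyclic for $U_z$. So $H^1(M;U_z)$ is the direct sum of the groups computed for the $N$ summands, and it is one-dimensional. Since $\{j,j'\}$ crosses $\{i,i'\}$, equation \eqref{live} shows that a nonzero class vanishes on exactly one of $c_j,c_{j'}$.

\emph{Extending over $V$.} Take homology with coefficients in $R\otimes\C[t^{\pm1}]$. The modules $H_*(V)$ are torsion, because an $\ell$-power cyclic cover of the infinite cyclic cover of $V$ has finite dimensional rational homology \cite[Lemma 4]{CG}. By duality so are $H_*(V,M)$ and $H_*(M)$. Duality also identifies $\partial:H_2(V,M)\to H_1(M)$ with the $\operatorname{Ext}^1$-dual of $\iota:H_1(M)\to H_1(V)$, with $t$ replaced by $t^{-1}$. So if $\iota$ vanishes on the $\theta^{-1}$-primary part, then $\partial$ vanishes on the $\theta$-primary part, and $\iota$ is injective there.

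Since $D_z$ is injective, the groups $H^1(\,\cdot\,;U_z)$ are the duals of these two primary parts of $H_1$. They are nonzero for $M$. Hence, for one of the two values of $z$, some cocycle $f$ on $\pi_1(V)$ restricts to a nonzero class on $M$.

Together, $f$, $\delta$ and the abelianization define
\[
\phi:\pi_1(V)\to U_z\rtimes(\Z/\ell^s\rtimes\Z).
\]
It sends a live $c_k$ to $f(c_k)$, which lies in the torsion-free group $U_z$. The image $\Gamma$ satisfies the hypothesis of (R3). It is finitely generated and has a metabelian subgroup of index two, so it is residually finite \cite{Ha}.
\end{proof}

Name the indices so that $\phi(c_j)$ has infinite order and $\phi(c_{j'})=1$. Choose a prime $\ell'$ dividing $q$, and let $\delta'$ be a dihedral extension of $\chi_{jj'}$ modulo $\ell'$. Form $\phi':\pi_1(V)\to G=C\rtimes\Gamma$ as in section \ref{algtop}. Then $\phi'(c_j)$ has infinite order and $\phi'(c_{j'})$ has order $\ell'$. We regard $\phi$ as a map to $G$ through the inclusion $\Gamma\subset G$.

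\begin{proposition}\label{compare}
There is an absolute constant $C_0$ such that
\[
b_1^{(2)}(M,\phi')\le b_1^{(2)}(M,\phi)+C_0,\qquad|\rho(M,\phi')-\rho(M,\phi)|\ge\tfrac4{27}q-C_0 .
\]
\end{proposition}
\begin{proof}
We write $O(1)$ for a quantity bounded by an absolute constant. The twist regions $j$ and $j'$ separate the rest of the diagram into two 2-string tangles. We place the other $N-1$ summands in one of them. Let $A\subset M$ be the disjoint union of the two tangle exteriors, and let $Q$ be the closure of $M\setminus A$. Their common boundary $\Sigma$ consists of two surfaces of genus two.

On each component of $A$, the map $\delta'$ sends all Wirtinger generators to one reflection. Since $|C|$ is odd, $\phi'$ is conjugate to $\phi$ there by an element of $C$. We may therefore choose maps $M\to BG$ inducing $\phi$ and $\phi'$ that agree on $A$.

The manifold $Q$ is the exterior of the four arcs of the two twist regions in the complement of two balls, with the surgery solid torus attached along four annuli. Remove neighborhoods of the curves $c_j$ and $c_{j'}$ and undo the full twists. The resulting manifold $Q^\circ$, with meridian and longitude $\mer,\lon$ marked on each new torus, belongs to a finite list independent of all our data. We recover $Q$ by filling along the slopes $\mer-m_k\lon$ for $k=j,j'$, with $\lon$ suitably oriented. The curve $\lon$ represents $c_k^{\pm1}$.

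In particular $\pi_1(Q)$ has $O(1)$ generators, so the first $L^2$-Betti numbers of $Q$ are $O(1)$. The Mayer--Vietoris sequence shows that $b_1^{(2)}(M,\phi)$ and $b_1^{(2)}(M,\phi')$ both differ from $b_1^{(2)}(A,\phi)$ by $O(1)$. This proves the first inequality.

Give the double $Q\cup_\Sigma-Q$ the map to $BG$ defined by $\phi'$ on one half and by $\phi$ on the other. By lemma \ref{wall},
\[
\rho(M,\phi')-\rho(M,\phi)=\rho(Q\cup_\Sigma-Q)+O(1).
\]
The double contains four filling solid tori, and we replace each by a fixed piece. By lemma \ref{wall}, each replacement changes $\rho$ by $O(1)$ plus the $\rho$-invariant of the union of the old and new pieces.

Consider first the two solid tori around $c_{j'}$. The slope
\[
2\mer-\lon=2(\mer-m_{j'}\lon)+p_{j'}\lon
\]
is killed by both $\phi$ and $\phi'$, since $\ell'$ divides $p_{j'}$. Refill along this slope. In each case the union of the old and new pieces is $\pm L(q,2)$, with fundamental group generated by $\lon$. For $\phi$ its $\rho$-invariant is zero. For $\phi'$ it has absolute value at least $\frac4{27}q-1$, by (R4).

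Next replace each solid torus around $c_j$ by $F\times S^1$, where $F$ is a once-punctured torus, $\partial F=\mer$ and $S^1=\lon$. The union of the old and new pieces is a circle bundle $E$ over $T^2$ with fiber $\lon$. The fiber has infinite order in $\pi_1(E)$, and so do its images under $\phi$ and $\phi'$. Enlarge $G$ to the amalgamated product
\[
\pi_1(E)*_{\Z}G*_{\Z}\pi_1(E),
\]
identifying the fiber with $\phi(\lon)$ in one copy and with $\phi'(\lon)$ in the other. The map then extends over both new pieces and is injective on both copies of $\pi_1(E)$. The two copies of $E$ have opposite orientations, so their $\rho$-invariants cancel.

After the four replacements we have a closed 3-manifold from a fixed finite list. Its $\rho$-invariant is $O(1)$ by (R1). This proves the second inequality.
\end{proof}

Propositions \ref{twoprimes} and \ref{compare} now give
\[
\tfrac4{27}q-C_0\le|\rho(M,\phi')|\le b_1^{(2)}(M,\phi')\le C_0 .
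\]
So part (c) holds with any $q_0>\frac{27}2C_0$, and theorem \ref{main} is proved. \hfill$\square$

\vskip3mm
We close with a comment on the remaining cases. Section \ref{covers} uses the ribbon hypothesis only through the surjectivity of $\pi_1(Y)\to\pi_1(W)$, so part (b) holds for smooth homotopy-ribbon disks as well. Section \ref{final} uses the size of the parameters only to dominate the bounded errors in proposition \ref{compare}. One route to the slice-ribbon conjecture for all $|p_i|\ge3$ would be to evaluate those errors exactly.

\end{document}
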